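# Walls and cut points in boundaries of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that the boundary of a one-ended hyperbolic group has no global cut point. In particular, we recover Bowditch's theorem for strongly accessible groups. The argument uses mod 2 cochains on the Rips complex, and needs no real trees, splittings or accessibility.

## 0 Introduction

This paper concerns the connectedness properties of the boundary, $\partial\Gamma$, of a hyperbolic group $\Gamma$. If $\Gamma$ is one-ended, then $\partial\Gamma$ is a continuum. A point $p\in\partial\Gamma$ is a "global cut point" if $\partial\Gamma\setminus\{p\}$ is disconnected. Bestvina and Mess [BeM] showed that $\partial\Gamma$ is locally connected if there is no such point. An account of their work and its consequences is given in [HR].

Bowditch [Bo1, Theorem 9.3] ruled out global cut points when $\Gamma$ is "strongly accessible". This means that some finite sequence of splittings over finite and two-ended subgroups reduces $\Gamma$ to groups with no further splitting of this kind. We give a direct proof, in which that hypothesis plays no part (Theorem 4.2):

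**Theorem.** *The boundary of a one-ended hyperbolic group has no global cut point.*

In this generality the statement is due to Swarup [Swa], building on work of Bowditch and Levitt. Only the proof is new.

The earlier proofs of which we are aware all begin in the same way. One first organises the cut points into a treelike space, and shows that a suitable quotient of it is non-trivial [Bo2]; see also [Swe]. One then passes to an isometric action on an $\mathbb R$-tree [Bo3, L], and applies the Rips machine [BeF] to split $\Gamma$ over a two-ended subgroup. A further argument about splittings is still required. This is an induction along the hierarchy in [Bo1], and an accessibility argument in [Swa]. The same route is followed in [Bo4] and, for relatively hyperbolic groups, in [DaH]. We use none of these results. The only facts we quote in the proof are the textbook properties of hyperbolic groups listed in Section 1.

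The idea is as follows. A cut point divides $\Gamma$ into two parts, separated by a "wall" in the Rips complex which accumulates only at the cut point. Translates of this wall through a given edge are linearly ordered, and any two of them share only finitely many edges. By sliding cycles from one wall to the next, we show that any finite part of a wall lies in a finite piece which is bounded by cuts of uniformly bounded diameter. All but finitely many such cuts can be capped off near where they lie. Capping off a large piece of wall gives a finite cocycle which some line crosses an odd number of times. This is impossible in a one-ended group.

Several ingredients have precedents. The walls are unions of Dunwoody's tracks [Du]. The nesting of cut points is classical, and is also the starting point of [Bo2] and [Swe]. Lemma 3.1 is a form of the non-nesting property used in [Bo3, L]. Section 3 owes most to the theory of systems of isometries: Gaboriau, Levitt and Paulin [GaLP] make leaves finite by trimming the ends of bands, and Gaboriau [Ga] removes loops from leaves by restricting generators. We adapt these two ideas to a setting with no transverse measure. The passage from short cycles to small cuts is the argument of Timár [T, Theorem 5.1]. The nearest relative of the last step that we know is Papasoglu's result that a half-line cannot coarsely separate a one-ended finitely presented group [P].

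Section 1 fixes notation. In Section 2, we turn a cut point into a family of half-spaces. In Section 3, we analyse their walls, and in Section 4 we deduce the theorem.

## 1 Cochains and limit points

In this section, we collect the standard facts that we shall need. References are [GhH, Chapters 4, 7 and 8] and [BrH, Chapters III.H and III.$\Gamma$].

Throughout, $\Gamma$ is a one-ended hyperbolic group. Whenever $\Gamma$ acts on a set, we write $\Gamma(x)$ for the stabiliser of an element $x$. Let $X$ be the 2-skeleton of a Rips complex of $\Gamma$ with large parameter. It is a locally finite, simply connected simplicial complex with vertex set $\Gamma$, and $\Gamma$ acts on it with finitely many orbits of simplices. Its 1-skeleton is a Cayley graph, whose metric we denote by $d$. The space $\Gamma\cup\partial\Gamma$ is compact and metrisable, and the following hold.

**(H1)** $\partial\Gamma$ is connected and infinite. Any two of its points are joined by a biinfinite geodesic.

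**(H2)** Suppose that $x_k\in\Gamma$ tend to $\xi\in\partial\Gamma$. If $d(x_k,y_k)$ is bounded, then $y_k\to\xi$. If $y_k\to\xi$, and $w_k$ lies on a geodesic from $x_k$ to $y_k$, then $w_k\to\xi$.

**(H3)** If $x_k\to\xi\in\partial\Gamma$ and $x_k^{-1}\to\eta\in\partial\Gamma$, then $x_k\zeta\to\xi$ for every $\zeta\in\partial\Gamma\setminus\{\eta\}$.

**(H4)** If $p\in\partial\Gamma$ and $\Gamma(p)$ is infinite, then $\Gamma(p)$ fixes a second point, $q$, and has the form $F\rtimes\langle g\rangle$. Here $F$ is finite, and $g^k\to p$ uniformly on compact subsets of $\partial\Gamma\setminus\{q\}$ as $k\to+\infty$.

Cochains on $X$ have coefficients in $\mathbb Z/2$. We identify a cochain with its support, so that addition is symmetric difference, and we write $\delta$ for the coboundary. Thus, if $f\subseteq\Gamma$, then $\delta f$ is the set of edges with exactly one endpoint in $f$. Since $X$ is simply connected, every 1-cocycle has the form $\delta f$. Since $\Gamma$ is one-ended, every finite 1-cocycle has the form $\delta f$ with $f$ finite.

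A cochain *accumulates* at $\xi\in\partial\Gamma$ if $\xi$ lies in the closure of the set of vertices of its simplices. A cochain which accumulates nowhere is finite. Two cochains *agree near* $\xi$ if their sum does not accumulate at $\xi$. By (H2), the same is then true of their coboundaries.

**Lemma 1.1.** *If $f\subseteq\Gamma$ and $\delta f$ does not accumulate at $\xi$, then $f$ agrees near $\xi$ with either $\emptyset$ or $\Gamma$.*

*Proof.* Otherwise, there are $x_k\in f$ and $y_k\notin f$, both tending to $\xi$. A geodesic from $x_k$ to $y_k$ contains an edge of $\delta f$, and these edges accumulate at $\xi$ by (H2). ∎

## 2 Half-spaces

From here until the proof of Theorem 4.2 is complete, we suppose that $p$ is a global cut point of $\partial\Gamma$. In this section, we use it to construct a nested family of subsets of $\Gamma$. We first choose a side of $p$ which behaves well under $\Gamma(p)$.

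**Lemma 2.1.** *There is a partition $\partial\Gamma=U\sqcup\{p\}\sqcup V$, with $U$ and $V$ open and non-empty, such that $hU=U$ for finitely many $h\in\Gamma(p)$, and $hU\cap U=\emptyset$ for all other $h\in\Gamma(p)$.*

*Proof.* In this proof, "clopen" refers to the space $\partial\Gamma\setminus\{p\}$. Let $U_0$ be a non-empty proper clopen subset. If $\Gamma(p)$ is finite, take $U$ to be an atom of the finite Boolean algebra generated by the $\Gamma(p)$-translates of $U_0$.

Otherwise, let $q$, $F$ and $g$ be as in (H4). Passing to the complement if necessary, we can assume that $q\notin U_0$. Replacing $U_0$ by $FU_0$, we can also assume that it is $F$-invariant. Since $U_0\cup\{p\}$ is compact, the sets $g^kU_0$ converge uniformly to $p$ as $k\to+\infty$. Hence
$$U=U_0\setminus\bigcup_{k\ge1}g^kU_0$$
is clopen. It is $F$-invariant, omits $q$, and is disjoint from $g^kU$ for all $k\neq0$. It is also non-empty: if $u\in U_0$, and $k\geq0$ is greatest such that $u\in g^kU_0$, then $g^{-k}u\in U$. ∎

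The closed set $U\cup\{p\}$ is connected. For if it were partitioned into two non-empty closed sets, the one omitting $p$ would be open and closed in $\partial\Gamma$. In particular, it is the closure of $U$. The same applies to $V\cup\{p\}$.

Fix three distinct points $m_1,m_2,m_3\in\partial\Gamma$, and set
$$H_0=\{x\in\Gamma\mid \text{at least two of } xm_1,\ xm_2,\ xm_3 \text{ lie in } U\}.$$

**Lemma 2.2.** *The set $H_0$ agrees with $\Gamma$ near each point of $U$, and with $\emptyset$ near each point of $V$. In particular, $\delta H_0$ can accumulate only at $p$.*

*Proof.* Suppose that $x_k\to\xi\in\partial\Gamma$. After passing to a subsequence, (H3) shows that at least two of the three sequences $(x_km_i)_k$ tend to $\xi$. Along this subsequence, $x_k$ is eventually in $H_0$ if $\xi\in U$, and eventually outside $H_0$ if $\xi\in V$. ∎

Let $\mathcal H=\{gH_0\mid g\in\Gamma\}$. We call its elements *half-spaces*. If $H=gH_0$, we write $U_H=gU$, $V_H=gV$ and $p_H=gp$. These depend only on $H$, since $H$ and its complement accumulate precisely on $gU\cup\{gp\}$ and $gV\cup\{gp\}$ respectively. Note that $x\in H$ if and only if at least two of the points $xm_i$ lie in $U_H$. By Lemma 2.1, the stabiliser $\Gamma(H)$ is finite.

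**Lemma 2.3.** *Suppose that two distinct half-spaces both contain $x$ and both omit $y$, where $x,y\in\Gamma$. Then they can be labelled $H,H'$ so that*
$$H\subseteq H',\qquad p_H\in U_{H'},\qquad p_{H'}\in V_H.$$
*Moreover, $\delta H\cap\delta H'$ is finite.*

*Proof.* Two majorities of a three-element set intersect. Thus some $xm_i$ lies in $U_H\cap U_{H'}$, and some $ym_j$ lies outside $U_H\cup U_{H'}$. If $p_H=p_{H'}$, then Lemma 2.1 gives $U_H=U_{H'}$, and so $H=H'$. Therefore $p_H\ne p_{H'}$, and $\delta H\cap\delta H'$ is finite by Lemma 2.2.

Suppose that both $p_{H'}\in U_H$ and $p_H\in U_{H'}$. The connected set $V_H\cup\{p_H\}$ then omits $p_{H'}$ and meets $U_{H'}$, so it lies in $U_{H'}$. This gives $U_H\cup U_{H'}=\partial\Gamma$, which is false.

After relabelling, we therefore have $p_{H'}\in V_H$. Now the connected set $U_H\cup\{p_H\}$ omits $p_{H'}$ and meets $U_{H'}$, so it lies in $U_{H'}$. It follows that $p_H\in U_{H'}$ and $H\subseteq H'$. ∎

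## 3 Walls

The aim of this section is Proposition 3.5, which cuts up walls along sets of bounded diameter. The argument is combinatorial. Of Section 2, it uses only that $\mathcal H$ is a single orbit with finite stabilisers, together with the inclusion and finiteness statements of Lemma 2.3.

A *corner* is a pair $c=(t,I)$, where $t$ is a triangle of $X$ and $I$ is a non-empty proper subset of its vertices. Its two *sides* are the edges of $t$ with exactly one endpoint in $I$. A set $A\subseteq\Gamma$ *has* the corner $c$ if $A\cap t=I$. Note that if two nested sets have the corner $c$, then so does any set between them.

The *wall* of $A$ is the locally finite graph whose vertex set is $\delta A$, and whose edges are the corners of $A$, each joining its two sides. A set of corners of $A$ is *connected* if it spans a connected subgraph. A *cycle of $A$* is a finite set of corners of $A$ in which each edge of $X$ occurs as a side an even number of times.

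Distances and diameters of sets of simplices or corners are measured with $d$, using the vertices of the underlying simplices. We write $B(c,n)$ for the set of elements of $\Gamma$ within distance $n$ of the triangle of $c$.

Let $\mathcal H(c)$ be the set of half-spaces which have the corner $c$. By Lemma 2.3, it is a chain under inclusion. Let $\mathcal H^-(c)$ be the same chain with its greatest element removed, if it has one.

**Definition.** A *ceiling* of $c$ is the union of the members of $\mathcal H(c)$, or of $\mathcal H^-(c)$, provided that the chain in question is non-empty. If $S$ is a ceiling, $E(S)$ denotes the set of corners of which it is a ceiling.

A ceiling of $c$ has the corner $c$. On any given finite set, it agrees with all sufficiently large members of the chain which defines it. Since each corner has at most two ceilings, there are only finitely many $\Gamma$-orbits of pairs $(c,S)$ with $S$ a ceiling of $c$.

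**Lemma 3.1.** *There is a constant $D$ such that $\operatorname{diam}E(S)\le D$ for every ceiling $S$.*

*Proof.* Since there are finitely many orbits of pairs $(c,S)$, it is enough to show that $\Gamma(S)$ is finite.

Write $S$ as the union of a non-empty chain $\mathcal C\subseteq\mathcal H(c)$, and let $g\in\Gamma(S)$. Any sufficiently large $H\in\mathcal C$ agrees with $S$ on the triangle of $g^{-1}c$. For such $H$, we have $gH\in\mathcal H(c)$, so $H$ and $gH$ are nested. We claim that they are equal.

If not, then after replacing $g$ by $g^{-1}$ if necessary, we have
$$H\subsetneq gH\subsetneq g^2H\subsetneq\cdots\subseteq S .$$
Thus $g$ has infinite order, and $g^kH$ has the corner $c$ for all $k\ge0$. If $e$ is a side of $c$, it follows that $g^{-k}e\in\delta H\cap\delta(gH)$ for all $k\ge0$. This contradicts Lemma 2.3, and proves the claim.

Every finite subset of $\Gamma(S)$ therefore stabilises some half-space. Hence $|\Gamma(S)|\le|\Gamma(H_0)|$. ∎

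**Definition.** A corner $c$ of a half-space $H$ is *$n$-high in $H$* if it has a ceiling $S\supseteq H$ which agrees with $H$ on $B(c,n)$. We call $S$ a *witness*.

**Lemma 3.2.** *For each $r$ there is some $n\ge r$ with the following property. If $c$ and $c'$ are $n$-high in the same half-space, with witnesses $S$ and $S'$, and $\operatorname{diam}\{c,c'\}\le r$, then $S=S'$.*

*Proof.* Consider quadruples $(c,c',S,S')$, where $\operatorname{diam}\{c,c'\}\le r$, and $S\neq S'$ are ceilings of $c$ and $c'$ respectively. These fall into finitely many orbits. Choose $n\ge r$ so that, in each case, $S$ and $S'$ differ at some point of $B(c,n)\cap B(c',n)$. ∎

If we try to slide a connected piece of a wall through larger and larger half-spaces, then one of its corners is the first to obstruct us. The next lemma says this, and shows that for a large piece the obstructing corner must already be high.

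**Lemma 3.3.** *Let $Y$ be a finite, non-empty, connected set of corners of a half-space $H$.*

1. *There is some $c\in Y$ such that every member of $\mathcal H(c)$ containing $H$ has all the corners in $Y$.*
2. *If such a corner $c$ is not $n$-high in $H$, then $\operatorname{diam}Y\le R(n)$, where $R(n)$ is independent of $H$ and $Y$.*

*Proof.* (1) Write $\mathcal U(Y)$ for the set of half-spaces which contain $H$ and have all the corners in $Y$. We show, by induction on $|Y|$, that $\mathcal U(Y)=\mathcal U(\{c\})$ for some $c\in Y$.

If $|Y|>1$, write $Y=Y'\sqcup\{c'\}$, where $Y'$ is connected and some corner in $Y'$ shares a side, $e$, with $c'$. By Lemma 2.3, the half-spaces $H'\supseteq H$ with $e\in\delta H'$ form a chain. Both $\mathcal U(Y')$ and $\mathcal U(\{c'\})$ are initial segments of this chain. Their intersection, $\mathcal U(Y)$, is therefore equal to one of them, and the induction proceeds.

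(2) As there are finitely many orbits of corners, it is enough to find a bound for each fixed $c$. If $\mathcal H(c)$ has only one member, that member is a ceiling, and $c$ is $n$-high in it. Otherwise, choose $H_1\in\mathcal H^-(c)$ which agrees with $\bigcup\mathcal H^-(c)$ on $B(c,n)$, and choose $H_2\in\mathcal H(c)$ with $H_1\subsetneq H_2$. These choices depend only on $c$ and $n$.

Suppose that $H\not\subseteq H_1$. Then either $H$ is the greatest member of $\mathcal H(c)$, and is itself a ceiling of $c$, or else $H_1\subseteq H\subseteq\bigcup\mathcal H^-(c)$. In both cases, $c$ is $n$-high in $H$.

Thus, if $c$ is not $n$-high in $H$, we have $H\subseteq H_1\subseteq H_2$. By the choice of $c$, both $H_1$ and $H_2$ have all the corners in $Y$. The sides of these corners therefore lie in $\delta H_1\cap\delta H_2$, which is a fixed finite set by Lemma 2.3. ∎

We can now show that the cycles in a wall are generated by short ones.

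**Proposition 3.4.** *There is a constant $L$ such that every cycle of a half-space $H$ is a sum of cycles of $H$ of diameter at most $L$.*

*Proof.* Consider pairs $(S,z)$, where $S$ is a ceiling and $z$ is a non-empty set which is the intersection of $E(S)$ with some cycle of $S$. By Lemma 3.1, these pairs fall into finitely many orbits. There is therefore a constant $r$ such that, for each of them, some cycle $\beta$ of $S$ satisfies
$$\beta\cap E(S)=z,\qquad \operatorname{diam}\beta\le r .$$
Let $n$ be given by Lemma 3.2 for this $r$, and set $L=\max\{r,R(n+r)\}$.

Let $\lambda$ be a cycle of $H$. We argue by induction on the number of corners in $\lambda$ which are $n$-high in $H$. Treating its components separately, we can assume that $\lambda$ is non-empty and connected. Let $c\in\lambda$ be given by Lemma 3.3(1). If $c$ is not $(n+r)$-high in $H$, then $\operatorname{diam}\lambda\le L$, and we are done.

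Suppose, then, that $c$ is $(n+r)$-high in $H$, with witness $S$. Now $S$ is the union of those members of $\mathcal H(c)$ which lie between $H$ and $S$. Each of these has all the corners in $\lambda$, so $\lambda$ is a cycle of $S$. Put $z=\lambda\cap E(S)$, so that $c\in z$, and take $\beta$ as above.

For each $c'\in\beta$, we have $B(c',n)\subseteq B(c,n+r)$, and $H$ agrees with $S$ on this set. It follows that $\beta$ is a cycle of $H$, and that every corner in $z$ is $n$-high in $H$. Conversely, suppose that $c'\in\beta$ is $n$-high in $H$. Applying Lemma 3.2 to $c$ and $c'$, we see that its witness is $S$. Hence $c'\in\beta\cap E(S)=z$.

The $n$-high corners in $\beta$ are thus precisely those in $z$, which is a non-empty subset of $\lambda$. So $\lambda+\beta$ has fewer $n$-high corners than $\lambda$. Since $\operatorname{diam}\beta\le L$, the result follows by induction. ∎

Given $a\subseteq\delta H$, let $z$ be the set of corners of $H$ with exactly one side in $a$. If $z$ is finite, we call it a *cut of $H$*, namely the cut *determined by* $a$. Note that $\delta a=\bar z$, where $\bar z$ denotes the set of triangles underlying $z$. As in any graph, a finite set of corners of $H$ is a cut if and only if it meets every cycle of $H$ in an even number of corners.

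We say that a set of corners is *small* if it is non-empty and has diameter at most $D$.

**Proposition 3.5.** *Let $H$ be a half-space, and let $K\subseteq\delta H$ be finite. Then there is a finite set $\Phi$, with $K\subseteq\Phi\subseteq\delta H$, such that the cut determined by $\Phi$ is a disjoint union of small cuts of $H$.*

*Proof.* Let $n$ be given by Lemma 3.2 for $r=L$, and delete all the $n$-high corners from the wall of $H$. By Lemma 3.3, every finite connected set of the remaining corners has diameter at most $R(n)$. All components of the remaining graph are therefore finite. Let $\Phi$ be the union of the vertex sets of those components which meet $K$.

The cut, $z$, determined by $\Phi$ consists of $n$-high corners. Choose a witness for each, and group together the corners with the same witness. This gives a partition $z=z_1\sqcup\cdots\sqcup z_k$, in which each $z_i$ is small by Lemma 3.1.

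By Lemma 3.2, a cycle of $H$ of diameter at most $L$ meets at most one of the $z_i$. Since it meets $z$ evenly, it meets each $z_i$ evenly. By Proposition 3.4, the same is true of every cycle of $H$. Thus each $z_i$ is a cut of $H$. ∎

## 4 Global cut points

In this section, we return to the boundary and complete the proof. We say that a cut $z$ is *capped* by $b$ if $b$ is a finite set of edges of $X$ with $\delta b=\bar z$. We do not require $b$ to lie in a wall.

**Lemma 4.1.** *If a non-empty set of corners, $z$, is a cut of three distinct half-spaces, then it can be capped.*

*Proof.* The three half-spaces have a corner in common, so we can label them $H_1\subsetneq H_2\subsetneq H_3$. Abbreviate $p_{H_i}$, $U_{H_i}$ and $V_{H_i}$ to $p_i$, $U_i$ and $V_i$. By Lemma 2.3, $p_1\in U_2$ and $p_3\in V_2$.

For $i=1,3$, choose $a_i\subseteq\delta H_i$ with $\delta a_i=\bar z$. By Lemma 2.2, $a_i$ can accumulate only at $p_i$. Since $a_1+a_3$ is a cocycle, it equals $\delta f$ for some $f\subseteq\Gamma$. It does not accumulate at $p_2$. By Lemma 1.1, after replacing $f$ by its complement if necessary, $f$ agrees with $\emptyset$ near $p_2$. Set
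$$b=a_1+\delta(f\cap H_2),$$
so that $\delta b=\bar z$.

Near a point of $U_2$, the set $f\cap H_2$ agrees with $f$. So $b$ agrees there with $a_3$, which does not accumulate in $U_2$. Near a point of $V_2\cup\{p_2\}$, the set $f\cap H_2$ agrees with $\emptyset$. So $b$ agrees there with $a_1$, which does not accumulate in $V_2\cup\{p_2\}$. Thus $b$ accumulates nowhere, and is finite. ∎

**Theorem 4.2.** *If $\Gamma$ is a one-ended hyperbolic group, then $\partial\Gamma$ has no global cut point.*

*Proof.* Suppose that $p$ is a global cut point, and let $U$, $V$ and $H_0$ be as in Section 2. Let $\ell$ be a biinfinite geodesic in the 1-skeleton of $X$ joining a point of $U$ to a point of $V$. By Lemma 2.2, one end of $\ell$ lies in $H_0$ and the other lies outside it. Thus $\ell$ contains a finite, odd number of edges of $\delta H_0$.

There are only finitely many orbits of small sets of corners. Hence there is a constant $s$ such that any small cut which can be capped at all can be capped within its own $s$-neighbourhood. Call a small cut of $H_0$ *bad* if it cannot be capped, or if it comes within distance $s$ of $\ell$.

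We claim that there are only finitely many bad cuts. By Lemma 4.1, a small cut which cannot be capped is a cut of at most two half-spaces. There are thus only finitely many orbits of pairs $(z,H)$, where $z$ is a small cut of $H$ which cannot be capped. Since $\Gamma(H_0)$ is finite, only finitely many such pairs have $H=H_0$. Also, $p$ is not an endpoint of $\ell$. So, by Lemma 2.2 and (H2), only finitely many edges of $\delta H_0$ lie within any given distance of $\ell$. Hence only finitely many small cuts of $H_0$ come within distance $s$ of $\ell$. This proves the claim.

Let $K$ consist of the edges of $\delta H_0$ which lie in $\ell$, together with both sides of every corner of every bad cut. By Proposition 3.5, there is a finite set $\Phi$, with $K\subseteq\Phi\subseteq\delta H_0$, whose cut is a disjoint union of small cuts $z_1,\ldots,z_k$ of $H_0$. Every corner in $z_i$ has a side outside $\Phi$, so $z_i$ is not bad. We can therefore cap $z_i$ by a set $b_i$ which contains no edge of $\ell$.

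Since $\delta\Phi=\bar z_1+\cdots+\bar z_k$, the cochain
$$\Phi+b_1+\cdots+b_k$$
is a finite cocycle. Its edges in $\ell$ are precisely the edges of $\delta H_0$ in $\ell$, so their number is odd. But $\Gamma$ is one-ended, so this cocycle is the coboundary of a finite set of vertices, which $\ell$ enters and leaves equally often. This is a contradiction. ∎

Theorem 4.2 applies, in particular, to every one-ended hyperbolic group which is strongly accessible over finite and two-ended subgroups, and so gives Theorem 9.3 of [Bo1]. Combined with the result of [BeM] quoted in the introduction, it also shows that the boundary of every one-ended hyperbolic group is locally connected.
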